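\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\A{\mathcal A}
\newcommand\Z{\mathcal Z}
\newcommand\V{\mathcal V}
\newcommand\ep{\varepsilon}
\newcommand\ph{\varphi}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Positive currents as limits of almost holomorphic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cycle in an almost complex manifold is $\ep$-holomorphic if all its tangent planes are $\ep$-close to complex subspaces.
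We show that every closed strongly positive current on a closed almost complex manifold is a limit of rescaled $\ep$-holomorphic cycles, for every $\ep>0$.
Two-dimensional currents are approximated by smooth closed surfaces, which are embedded if the manifold has dimension at least six.
As applications we find closed $\ep$-holomorphic surfaces in all closed almost complex manifolds, and we use them to characterize the almost complex structures tamed by a symplectic form.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a closed connected almost complex manifold of dimension $2n$, equipped with a Hermitian metric, and suppose $0<k<n$.
A current of dimension $2k$ on $M$ is strongly positive if it is a superposition of complex tangent $k$-planes with respect to a finite positive measure.
An oriented submanifold, or more generally a piecewise smooth cycle, will be called $\ep$-holomorphic if each of its tangent planes is within distance $\ep$ of a complex subspace.
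A weak limit of positive multiples of $\ep$-holomorphic cycles, with $\ep\to0$, is closed and strongly positive.
The purpose of this paper is to prove the converse.

Closed positive currents are the standard substitute for compact complex subvarieties.
Sullivan \cite{S76} showed that for $k=1$ nonzero ones always exist, and that they decide whether $J$ is tamed by a symplectic form.
Harvey and Lawson \cite{HL83} used positive currents to characterize K\"ahler manifolds.
These currents are produced by the Hahn--Banach theorem, and one would like to know to what extent they come from compact geometric objects.
On projective manifolds, Demailly \cite{D82} asked whether a closed strongly positive current, whose class lies in the span of the rational Hodge classes, is a limit of positive combinations of subvarieties.
He proved this in codimension one and showed that the general statement would imply the Hodge conjecture.
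Babaee and Huh \cite{BH17} found a counterexample with $k=2$ and $n=4$.
Without projectivity the analogous statement fails already for $k=1$, since there are complex tori without curves.

Donaldson \cite{D96} discovered that the situation improves if a small error in the tangent planes is permitted.
Given an integral symplectic form $\omega$ compatible with $J$, he constructed $\ep$-holomorphic submanifolds of real codimension two which, after rescaling, converge to the current $\omega$.
His method, extended by Auroux \cite{A97}, also yields submanifolds of higher codimension.
It is based on sections of high powers of a positive line bundle and is therefore tied to $\omega$.
To our knowledge, it has remained open whether an arbitrary closed strongly positive current can be approximated in this way, and whether closed $\ep$-holomorphic surfaces exist at all in the absence of a symplectic form.

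Several weaker forms of approximation are known.
The methods of Federer \cite{F74} provide cycles whose tangent planes are close to complex on average.
Burago and Ivanov \cite{BI04}, and De~Rosa, Lei and Young \cite{DLY}, construct polyhedral chains in Euclidean space whose tangent planes approximate a prescribed distribution in the sense of measures.
Approximation in this sense leaves an exceptional part of small area.
Gromov's $h$-principle \cite{G86} gives many symplectic surfaces in dimension at least six, without keeping their tangent planes close to complex lines.

We will answer both questions affirmatively, with no integrability, symplectic or rationality assumption.
More precisely, every nonzero closed strongly positive current $T$ is a weak limit
\[
T=\lim_{j\to\infty}\tfrac1{m_j}Z_j
\]
where $Z_j$ is an integral $\ep_j$-holomorphic cycle and $\ep_j\to0$.
If the homology class of $T$ is rational, we can arrange $[Z_j]=m_j[T]$.
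For $k=1$ the $Z_j$ may be taken to be smoothly immersed closed surfaces, and embedded ones if $n\geq3$, see Theorem~\ref{T:main} below.
It follows that, in dimension at least six, every almost complex structure acquires a closed holomorphic curve after a $C^0$ small perturbation.
It also follows that $J$ fails to be tamed if and only if there are null-homologous $\ep$-holomorphic surfaces for every $\ep>0$.
We do not obtain smooth cycles for $k\geq2$, nor embedded surfaces in dimension four, and the proof gives no bound on $m_j$.

The argument works for other families of tangent planes too, and we present it in this generality.
In Section~\ref{S:cells} we study polyhedral chains with prescribed directions and prove a Harnack type comparison between their cells.
In Section~\ref{S:weights} we use this comparison to turn nonnegative linear functionals on such chains into differential forms.
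Section~\ref{S:approx} contains the approximation theorems and their consequences.

\section{Directed polyhedral chains}\label{S:cells}

Let $M$ be a closed connected Riemannian manifold and suppose $1\leq d<\dim M$.
We identify oriented $d$-planes with unit simple $d$-vectors.
Let $E\to M$ be a smooth subbundle of the Grassmann bundle of oriented tangent $d$-planes, whose fibers are closed manifolds.
We assume:
\begin{enumerate}[(E1)]
\item Every fiber $E_x$ is connected.
\item Every hyperplane in $T_xM$ contains a plane belonging to $E_x$.
\item The projection induces a surjection $H_d(E;\R)\to H_d(M;\R)$.
\end{enumerate}
A $d$-current $T$ on $M$ is called \emph{$E$-positive} if there is a finite positive measure $\lambda$ on $E$ such that
\begin{equation}\label{E:positive}
T(\eta)=\int_E\eta_x(\xi)\,d\lambda(x,\xi),\qquad\eta\in\Omega^d(M).
\end{equation}
Currents will always carry the weak topology.

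In this section we consider polyhedral chains whose directions are close to $E$.
In Proposition~\ref{P:harnack} we will show that each cell, taken with sufficiently large multiplicity, can be deformed rel boundary so as to contain any other cell.
In Proposition~\ref{P:periods} we will show that, if negative coefficients are allowed, there are enough cycles to detect exact forms.

\subsection{Background and examples}

Apart from the Hahn--Banach theorem we will need the following classical facts.

\begin{lemma}\label{L:classics}
The following hold true:
\begin{enumerate}[(a)]
\item\label{I:mean}
On the space of all bounded functions $\R^N\to\R$ with compact support there is a positive, translation invariant linear functional $I$ which agrees with the Lebesgue integral on continuous functions.
\item\label{I:minors}
A function on a space of real matrices which is affine along every line of rank one direction is a linear combination of minors, including the constant $1$.
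\item\label{I:transfer}
Consider a smooth bundle over a closed manifold, with compact Lie structure group, whose fiber is a closed manifold of nonzero Euler characteristic.
Then the projection is surjective in real homology.
\end{enumerate}
\end{lemma}

For (\ref{I:mean}), apply an invariant mean of the discrete abelian group $\R^N/\mathbb Z^N$, see \cite{P88}, to the periodization of the function.
On continuous functions such a mean is the Haar integral.
For (\ref{I:minors}) see \cite{B77} or \cite[Theorem~5.20]{Da08}.
The statement in (\ref{I:transfer}) follows from the transfer of Becker and Gottlieb \cite{BG75}.

\begin{example}\label{Ex:complex}
Suppose $M$ is almost Hermitian of dimension $2n$ and $0<k<n$.
The bundle of complex $k$-planes satisfies (E1)--(E3).
Indeed, a real hyperplane contains a complex hyperplane, and complex Grassmannians are connected with positive Euler characteristic.
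Here the $E$-positive currents are the strongly positive currents of bidimension $(k,k)$.
\end{example}

\begin{example}\label{Ex:G2}
The associative and the coassociative planes of a $G_2$ structure, and the Cayley planes of a $\operatorname{Spin}(7)$ structure \cite{HL82}, also satisfy (E1)--(E3).
In each case the fiber is a quotient of the connected structure group by a subgroup of maximal rank, so its Euler characteristic is positive.
Condition (E2) holds because the structure group acts transitively on hyperplanes.
\end{example}

\subsection{Cells}

We embed $M$ isometrically in some $\R^N$ and let $\Gr$ denote the Grassmannian of oriented $d$-planes in $\R^N$, with an invariant Riemannian distance.
Open balls in $\R^N$ and in $\Gr$ are denoted by $B(\cdot,\cdot)$.
Throughout, $r>0$ is so small that the nearest point projection $\pi$ onto $M$ is smooth near the closure of the tube $U_r:=\{z\in\R^N:\dist(z,M)<r\}$.
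Put
\[
\V_r:=\bigl\{(z,\xi)\in U_r\times\Gr:\dist(\xi,E_{\pi(z)})<r\bigr\}.
\]
This is an open set whose fibers over $U_r$ are connected by (E1).
The closure of $\V_{r/2}$ is a compact subset of $\V_r$.

An \emph{$r$-cell} is an oriented compact convex $d$-dimensional polytope $P\subseteq\R^N$ such that $P\times\{\xi\}\subseteq\V_r$, where $\xi\in\Gr$ denotes the direction of $P$.
We regard cells as currents, so that a cell is the sum of the pieces of any subdivision.
Let $\A_r$ denote the real linear span of the $r$-cells and $\A_r^+$ the cone of their finite linear combinations with nonnegative coefficients.
The corresponding sets of cycles are
\[
\Z_r:=\{Z\in\A_r:\partial Z=0\}\qquad\text{and}\qquad\Z_r^+:=\Z_r\cap\A_r^+.
\]
For $A,A'\in\A_r$ we write $A\preceq A'$ if there exists $R\in\A_r^+$ such that $A+R-A'$ is a cycle which is null-homologous in $U_r$.
This relation is transitive, and it is compatible with sums and positive multiples.

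\begin{lemma}[Bending]\label{L:bend}
For every compact $K\subseteq\V_r$ there exists $\kappa>0$ with the following property.
Suppose $(z,\xi)\in K$ and $0<\rho\leq\kappa$.
Let $Q$ be a $d$-cube with center $z$, direction $\xi$ and side length $2\rho$, and let $P\subseteq B(z,\kappa\rho)$ be a convex $d$-polytope with direction in $B(\xi,\kappa)$.
Then $P$ and $Q$ are $r$-cells and $P\preceq Q$.
More precisely, there is $R\in\A_r^+$ such that $P+R-Q$ is a cycle of mass at most $3\vol(Q)$ in a ball centered at $z$, and these balls stay in a compact subset of $U_r$ depending only on $K$.
\end{lemma}

\begin{proof}
Let $C$ denote constants depending only on $d$ and $N$, and let $Q'\subseteq Q$ be the concentric cube of side length $\rho$.
For small $\kappa$, the affine span of $P$ is the graph over $z+\xi$ of an affine map $h$ with values in $\xi^\perp$, and $|h|\leq C\kappa\rho$ on $Q$.
Moreover, $P$ lies over $Q'$.

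Triangulate the region between $Q'$ and $Q$ according to a fixed pattern, using only the corners of the two cubes as vertices.
Extend $h|_{Q'}$ to $Q$, affinely on each simplex and by zero at the corners of $Q$.
The extension vanishes on $\partial Q$ and has slope at most $C\kappa$.
Its graph has boundary $\partial Q$ and can be subdivided into convex polytopes, one of which is $P$.
Let $R$ be the sum of the others.
All points and directions which occur are within distance $C\kappa$ of $z$ and $\xi$, respectively.
Since $K$ is compact and $\V_r$ is open, the assertions hold for small $\kappa$.
\end{proof}

\subsection{Comparison of cells}

A cube of size $\rho$ can thus be bent by an amount proportional to $\rho$, whereas a smooth hypersurface deviates from its tangent plane only by $O(\rho^2)$.
This is the reason for the following fact.

\begin{proposition}\label{P:harnack}
For any two $r$-cells $P_0$ and $P$ there exists $c>0$ such that $P\preceq cP_0$.
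\end{proposition}

\begin{proof}
Fix $P_0$ and call a cell $P$ \emph{dominated} if $P\preceq cP_0$ for some $c>0$.
Call $(z,\xi)\in\V_r$ \emph{good} if all cells of direction $\xi$ contained in some neighborhood of $z$ are dominated.
If $P$ has direction $\xi$ and $(z,\xi)$ is good for all $z\in P$, then a fine subdivision shows that $P$ is dominated.
It therefore suffices to show that every point of $\V_r$ is good.

If $(z,\xi)$ is good, then a small cube with center $z$ and direction $\xi$ is dominated.
By Lemma~\ref{L:bend}, $(z',\xi')$ is good for all $z'$ close to $z$ and all $\xi'\in B(\xi,\kappa)$.
Here $\kappa$ is uniform on compact subsets of $\V_r$.
Hence, for fixed $z$, the good directions form an open and closed subset of the connected fiber of $\V_r$.
Let $G\subseteq U_r$ be the set of points at which one, and hence every, direction in this fiber is good.
The set $G$ is open.
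It is nonempty, as one sees by applying Lemma~\ref{L:bend} to a small cube contained in $P_0$.

Suppose $G\neq U_r$.
Since $U_r$ is connected, there is an open ball $B\subseteq G$, of radius $a$ say, with a boundary point $z\in U_r\setminus G$.
Let $\nu$ be the outer unit normal of $B$ at $z$.
The space $\nu^\perp\cap T_{\pi(z)}M$ has codimension at most one in $T_{\pi(z)}M$.
By (E2) it contains a plane $\xi\in E_{\pi(z)}$.
Let $\kappa$ be associated with a compact neighborhood of $(z,\xi)$, and let $Q$ be a cube of direction $\xi$ and side length $2\rho$ centered at $z-\frac12\kappa\rho\nu$.
For small $\rho$ we have
\[
\bigl(a-\tfrac12\kappa\rho\bigr)^2+d\rho^2<a^2.
\]
Thus $Q\subseteq B\subseteq G$, and $Q$ is dominated.
The distance from $z$ to the center of $Q$ is less than $\kappa\rho$.
So $(z,\xi)$ is good by Lemma~\ref{L:bend}, a contradiction.
\end{proof}

\subsection{Periods}\label{SS:periods}

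We record two facts from linear algebra.
First, near $\xi=e_1\wedge\cdots\wedge e_d$ the Grassmannian is parametrized, up to positive factors, by
\begin{equation}\label{E:chart}
\xi(L):=(e_1+Le_1)\wedge\cdots\wedge(e_d+Le_d),\qquad L\in\operatorname{Hom}(\xi,\xi^\perp).
\end{equation}
The coordinates of $\xi(L)$ are the minors of $L$, and these are linearly independent polynomials.
In particular, every nonempty open subset of $\Gr$ spans $\Lambda^d\R^N$.

Second, let $W\subseteq\R^N$ be a subspace of dimension $d+1$, so that all elements of $\Lambda^dW\cong W^*$ are simple.
The \emph{$d$-vector} of an oriented $d$-polytope is its direction multiplied by its volume.
Consider the simplex spanned by $0$ and a basis of $W$.
The $d$-vectors of its facets through $0$ form the dual basis, up to a common factor, and the $d$-vectors of all facets add up to zero.
Hence, for every basis $a_1,\dotsc,a_{d+1}$ of $\Lambda^dW$ there is a simplex in $W$ whose facets have the $d$-vectors
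\begin{equation}\label{E:facets}
a_1,\dotsc,a_{d+1},\ -(a_1+\cdots+a_{d+1}),
\end{equation}
up to a common nonzero factor.

The second half of the next proof is a variant of Thurston's jiggling \cite{T74}, in which the vertices are moved by much more than the mesh.

\begin{proposition}\label{P:periods}
If $\beta\in\Omega^d(U_r)$ satisfies $Z(\beta)=0$ for all $Z\in\Z_r$, then $\beta$ is exact.
\end{proposition}

\begin{proof}
Let $(z,\xi)\in\V_r$ and let $W\supseteq\xi$ have dimension $d+1$.
Choose a basis of $\Lambda^dW$ consisting of vectors close to $\xi$, and let $S$ be a simplex as in \eqref{E:facets}.
For small $t>0$ every facet of $z+tS$ is an $r$-cell up to sign.
By Stokes' theorem $d\beta$ has integral zero over $z+tS$.
Letting $t\to0$ we get $d\beta_z(\xi\wedge v)=0$ for all $v\in\R^N$.
As $\xi$ ranges over an open set, $\beta$ is closed.

It remains to show that every class in $H_d(U_r;\R)\cong H_d(M;\R)$ has a representative in $\Z_r$.
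Choose $t>0$ such that $B(x,2t)\times B(\xi,t)\subseteq\V_r$ for all $(x,\xi)\in E$.
The closed manifold $E$ has triangulations of arbitrarily small mesh in which the valences of the vertices are uniformly bounded, for instance the edgewise subdivisions of a fixed triangulation.
Consider one of them and order its vertices.

For each vertex $y=(x,\xi)$ we choose, in turn, a vector $w(y)$ in the unit ball of the plane $\xi$.
We require that $w(y)$ has distance at least $c$ from the affine span of $w(y_1),\dotsc,w(y_j)$, whenever $y_1,\dotsc,y_j$ are earlier neighbors of $y$ and $1\leq j\leq d$.
Each of these boundedly many conditions excludes a subset of volume $O(c)$ from the unit ball of $\xi$.
So the choice is possible with some $c>0$ independent of the mesh.

Let $p$ be the map from the $d$-skeleton of $E$ to $\R^N$ which is affine on simplices and sends the vertex $y=(x,\xi)$ to $x+tw(y)$.
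Consider a $d$-simplex with vertices $y_i=(x_i,\xi_i)$.
The vectors $w(y_0),\dotsc,w(y_d)$ span a simplex of diameter at most $2$ and volume at least $c^d/d!$.
As the mesh tends to zero, their distances from the plane $\xi_0$ and the differences $x_i-x_0$ tend to zero uniformly.
For small mesh, the image of our simplex under $p$ therefore lies in $B(x_0,2t)$, and its direction lies in $B(\xi_0,t)$ up to sign.
Thus $p$ maps simplicial $d$-cycles into $\Z_r$.
Moreover, $p$ is linearly homotopic in $U_r$ to the bundle projection.
Now apply (E3).
\end{proof}

\section{Weights}\label{S:weights}

Let $\eta\in\Omega^d(U_r)$.
An \emph{$\eta$-weight} is a linear functional $\mu\colon\A_r\to\R$ such that
\[
\mu\geq0\text{ on }\A_r^+\qquad\text{and}\qquad\mu(Z)=Z(\eta)\text{ for all }Z\in\Z_r.
\]
No continuity or measurability is assumed.
In Proposition~\ref{P:form} we will show that averaging over small translations nevertheless turns a weight into a smooth differential form.
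This is in the spirit of Wolfe's representation of flat cochains by forms \cite{W57}; closed polyhedra are also used in \cite{BI04} to relate area functionals to linear ones.
In Proposition~\ref{P:dual} we will construct weights by duality.

\subsection{Regularization}

\begin{lemma}\label{L:bounded}
Let $\mu$ be an $\eta$-weight and let $K\subseteq\V_r$ be compact.
Then $\mu$ is bounded on the set of all cells $P$, of any direction $\xi$, with $P\times\{\xi\}\subseteq K$.
\end{lemma}

\begin{proof}
Take $\kappa$ from Lemma~\ref{L:bend} and cover $K$ by finitely many sets $B(z_i,\kappa^2/2)\times B(\xi_i,\kappa)$ with $(z_i,\xi_i)\in K$.
Let $Q_i$ be a cube of side length $2\kappa$ with center $z_i$ and direction $\xi_i$.
If $P$ has diameter less than $\kappa^2/2$, then that lemma applies to $P$ and some $Q_i$, and we obtain
\[
0\leq\mu(P)\leq\mu(P+R)=\mu(Q_i)+(P+R-Q_i)(\eta).
\]
The right hand side is bounded independently of $P$.
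A general $P$ is the sum of a bounded number of such small cells.
\end{proof}

Let $\delta>0$ be so small that the set of all $(z+v,\xi)$, with $(z,\xi)\in\overline{\V_{r/2}}$ and $|v|\leq3\delta$, is contained in $\V_r$.
Let $\ph$ be a smooth function on $\R^N$ of integral one which is positive on $B(0,\delta)$ and zero elsewhere.
With $I$ as in Lemma~\ref{L:classics}(\ref{I:mean}), and writing $A+v$ for the translate of a chain $A$, we put
\[
\mu_\ph(A):=I\bigl(v\mapsto\ph(v)\mu(A+v)\bigr),\qquad A\in\A_{r/2}.
\]
This is well defined by Lemma~\ref{L:bounded}.
The functional $\mu_\ph$ is linear and nonnegative on $\A_{r/2}^+$.
If $A$ is a cycle, then $I$ is applied to a continuous function.
Hence,
\begin{equation}\label{E:cycles}
\mu_\ph(Z)=Z(\eta_\ph),\qquad Z\in\Z_{r/2},
\end{equation}
where $\eta_\ph\in\Omega^d(U_{r/2})$ is given by $(\eta_\ph)_z=\int\ph(v)\eta_{z+v}\,dv$.

\begin{proposition}\label{P:form}
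For every $\eta$-weight $\mu$ there exists $\alpha\in\Omega^d(U_{r/2})$ such that the following hold true:
\begin{enumerate}[(a)]
\item\label{I:rep}
$\mu_\ph(A)=A(\alpha)$ for all $A\in\A_{r/2}$, and $\alpha_z(\xi)\geq0$ for all $(z,\xi)\in\V_{r/2}$.
\item\label{I:exact}
$\alpha-\eta_\ph$ is exact.
\item\label{I:zero}
If $\eta$ is closed and $\alpha_x(\xi)=0$ for some $(x,\xi)\in E$, then $\mu=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct a density for each direction $\xi$ separately.
Let $O_\xi$ be the open $2\delta$-neighborhood of $\{z:(z,\xi)\in\V_{r/2}\}$.
Choose a unit cube $Q_0$ of direction $\xi$ centered at the origin and put $Q_j:=2^{-j}Q_0$.
For large $j$ the formula
\[
I_j(g):=2^{jd}I\bigl(v\mapsto g(v)\mu(Q_j+v)\bigr),\qquad g\in C_c(O_\xi),
\]
defines a positive linear functional.
For $l\geq j$ the cube $Q_j$ is the sum of $2^{(l-j)d}$ translates $Q_l+w$ with $w\in Q_j$.
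If $j$ is large, depending on the support of $g$, translation invariance of $I$ gives
\begin{equation}\label{E:scales}
I_j(g)=I_l(g_{jl}),
\end{equation}
where $g_{jl}$ is the average of the corresponding translates $g(\cdot-w)$.

Apply \eqref{E:scales} with fixed large $j$ to a function $g\geq0$ which equals $1$ near a given compact set.
Then $g_{jl}=1$ on this set, and we see that the functionals $I_l$ are locally uniformly bounded.
For arbitrary $g$ we have $g_{jl}\to g$ uniformly as $l\geq j\to\infty$.
So \eqref{E:scales} shows that $I_j$ converges to a positive Radon measure $m_\xi$ on $O_\xi$.
For $(z,\xi)\in\V_{r/2}$ put
\[
f(z,\xi):=\int\ph(v-z)\,dm_\xi(v)=\lim_{j\to\infty}2^{jd}\mu_\ph(Q_j+z).
\]
This is a nonnegative smooth function of $z$, and the convergence is locally uniform in $z$.
Approximate an $(r/2)$-cell $P$ of direction $\xi$ from inside and from outside by unions of translates of $Q_j$ in its affine span.
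Since $\mu_\ph$ is nonnegative on cells, we obtain
\begin{equation}\label{E:density}
\mu_\ph(P)=\int_Pf(z,\xi)\,d\!\vol(z).
\end{equation}

Next we fix $z\in U_{r/2}$ and show that $f(z,\cdot)$ is the restriction of a linear form.
Let $D$ be the set of all $t\xi$ with $t\in\R\setminus\{0\}$ and $(z,\xi)\in\V_{r/2}$, and define $F(t\xi):=tf(z,\xi)$.
By \eqref{E:density} this is consistent even if both $\xi$ and $-\xi$ occur.
Let $S$ be a $(d+1)$-simplex whose facets have their $d$-vectors in $D$.
Then \eqref{E:cycles} and Stokes' theorem give $\mu_\ph(\partial(z+tS))=O(t^{d+1})$.
Comparing with \eqref{E:density}, we see that the values of $F$ on these $d$-vectors add up to zero.

Now let $W$ have dimension $d+1$ and suppose that $D_W:=D\cap\Lambda^dW$, an open subset of $\Lambda^dW$, is nonempty.
Choose a basis $b_1,\dotsc,b_{d+1}$ of $\Lambda^dW$ in $D_W$.
Using \eqref{E:facets} with $a_i=t_ib_i$ we find
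\[
F\Bigl(\sum t_ib_i\Bigr)=\sum t_iF(b_i),
\]
provided $\sum t_ib_i\in D_W$ and all $t_i$ are nonzero.
The linear forms obtained in this way from different bases agree on a dense subset of $D_W$, so they coincide.
Since every element of $D_W$ belongs to such a basis, $F$ is linear on all of $D_W$.

Along a line of rank one direction, the $d$-vector $\xi(L)$ in \eqref{E:chart} moves affinely inside one space $\Lambda^dW$.
Hence, for $(z,\xi)\in\V_{r/2}$, the function $L\mapsto F(\xi(L))$ is affine along all such lines in a small box around $0$.
In particular, it is affine in each matrix entry, so it is a polynomial on this box.
This polynomial is affine along every line of rank one direction, the condition being a polynomial identity.
By Lemma~\ref{L:classics}(\ref{I:minors}), $F$ agrees near $\xi$ with a linear form on $\Lambda^d\R^N$.
That form is unique, and thus locally constant in $\xi$.
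The fiber of $\V_{r/2}$ being connected, we obtain a single form $\alpha_z$ with $f(z,\xi)=\alpha_z(\xi)$.
Evaluating on a basis of $\Lambda^d\R^N$ chosen from this fiber, we see that $\alpha$ is smooth near $z$.
This proves (\ref{I:rep}).

The statement in (\ref{I:exact}) follows from (\ref{I:rep}), \eqref{E:cycles} and Proposition~\ref{P:periods}, applied with $r/2$.

To show (\ref{I:zero}), note that for closed $\eta$ the relation $A\preceq A'$ implies $\mu(A)\leq\mu(A')$.
From $f(x,\xi)=0$ we get $m_\xi(B(x,\delta))=0$.
Fix a large $j$.
If $g\geq0$ is supported in $B(x,\delta/2)$, then all $g_{jl}$ are bounded by a single function in $C_c(B(x,\delta))$.
Letting $l\to\infty$ in \eqref{E:scales} we find $I_j(g)=0$.
Consequently, the infimum of $v\mapsto\mu(Q_j+v)$ over any neighborhood of $x$ is zero.
By Lemma~\ref{L:bend} there is a small cell $P_0$ at $x$ such that $P_0\preceq Q_j+v$ for all $v$ near $x$.
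Thus $\mu(P_0)=0$.
By Proposition~\ref{P:harnack}, $\mu$ vanishes on every cell.
\end{proof}

\begin{corollary}\label{C:positive}
Suppose $\mu$ is an $\eta$-weight and $T$ is a closed $E$-positive current on $M$.
Then $T(\eta)\geq0$.
If, moreover, $T\neq0$, $\eta$ is closed and $T(\eta)=0$, then $\mu=0$.
\end{corollary}

\begin{proof}
By Proposition~\ref{P:form}(\ref{I:rep}) and (\ref{I:exact}) we have $T(\eta_\ph)=T(\alpha)\geq0$.
The first assertion follows as $\delta\to0$.
If $\eta$ is closed, then $\eta_\ph$ is cohomologous to $\eta$ on $U_{r/2}$.
In the situation of the second assertion we thus have $T(\alpha)=0$.
So $\alpha$ vanishes on the support of the nonzero measure $\lambda$ in \eqref{E:positive}, and Proposition~\ref{P:form}(\ref{I:zero}) applies.
\end{proof}

\subsection{Duality}

We will use the algebraic form of the Hahn--Banach theorem twice.
The first application shows that any chain can be closed up by adding cells with positive coefficients.

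\begin{proposition}\label{P:dual}
Suppose there exists a nonzero closed $E$-positive current.
Then the following hold true:
\begin{enumerate}[(a)]
\item\label{I:close}
$\partial\A_r^+=\partial\A_r$.
\item\label{I:weight}
If $\eta\in\Omega^d(U_r)$ satisfies $Z(\eta)\geq0$ for all $Z\in\Z_r^+$, then there exists an $\eta$-weight.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathcal B:=\partial\A_r$ and $\mathcal B^+:=\partial\A_r^+$.
Fix a cell $P_0$ and let $u:=\partial P_0$.
By Proposition~\ref{P:harnack}, for every $b\in\mathcal B$ there is $c\geq0$ with $cu-b\in\mathcal B^+$.

Suppose $-u\notin\mathcal B^+$.
Then
\[
q(b):=\inf\{c\in\R:cu-b\in\mathcal B^+\}
\]
satisfies $q(tu)=t$ for all $t\in\R$.
It is subadditive and positively homogeneous, and it is finite since $q(b)+q(-b)\geq q(0)=0$.
Hence there is a linear functional $\theta\leq q$ on $\mathcal B$ with $\theta(u)=1$.
For $b\in\mathcal B^+$ we have $\theta(-b)\leq q(-b)\leq0$.
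Thus $\theta\circ\partial$ is a nonzero weight for the form $\eta=0$.
This contradicts Corollary~\ref{C:positive}.
Therefore $-u\in\mathcal B^+$.
Given $b\in\mathcal B$, choose $c\geq0$ with $cu+b\in\mathcal B^+$.
Then $b=(cu+b)+c(-u)\in\mathcal B^+$, whence (\ref{I:close}).

To see (\ref{I:weight}), put
\[
p(b):=\inf\{A(\eta):A\in\A_r^+,\ \partial A=b\},\qquad b\in\mathcal B.
\]
By (\ref{I:close}) the set on the right is nonempty, and $p(0)=0$ by assumption.
As before, $p$ is finite and sublinear.
Choose a linear functional $\theta\leq p$.
Then $\mu(A):=A(\eta)-\theta(\partial A)$ is an $\eta$-weight.
\end{proof}

\section{Approximation of positive currents}\label{S:approx}

We now combine the results above to approximate closed $E$-positive currents by cycles.
For complex lines we then remove the edges and vertices of these cycles, losing only a constant factor in the angle.
The main result and its consequences are stated in the last subsection.

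\subsection{Approximation by cycles}

An \emph{$(E,\ep)$-cycle} is a closed current on $M$ which is a finite sum of smoothly immersed oriented $d$-simplices, repetitions being allowed, all of whose tangent planes are within distance $\ep$ of the corresponding fiber of $E$.

\begin{theorem}\label{T:cycles}
Suppose $E$ satisfies \textnormal{(E1)--(E3)}.
Let $T$ be a nonzero closed $E$-positive current, let $\mathcal N$ be a neighborhood of $T$, and let $r>0$ be small.
Then there exist an integer $m\geq1$ and a finite sum $Z$ of $r$-cells such that $\partial Z=0$ and $\frac1m\pi_*Z\in\mathcal N$.
If $[T]\in H_d(M;\R)$ is rational, we may assume $[\pi_*Z]=m[T]$.
The current $\pi_*Z$ is an $(E,Cr)$-cycle, where $C$ depends only on $M\subseteq\R^N$.
\end{theorem}

\begin{proof}
Suppose $\eta\in\Omega^d(M)$ is nonnegative on the convex cone $\pi_*\Z_r^+$.
By Proposition~\ref{P:dual}(\ref{I:weight}) there is a $\pi^*\eta$-weight, so $T(\eta)\geq0$ by Corollary~\ref{C:positive}.
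By the separation theorem, $T$ lies in the closure of $\pi_*\Z_r^+$.

Let $\Gamma\subseteq H_d(M;\R)$ be the convex cone of classes represented in $\pi_*\Z_r^+$.
We claim that $[T]$ is an interior point of $\Gamma$.
Otherwise there is a closed, nonexact form $\eta$ on $M$ which is nonnegative on $\Gamma$ and satisfies $T(\eta)\leq0$.
Again there is a $\pi^*\eta$-weight, and this time it vanishes by Corollary~\ref{C:positive}.
Hence $Z(\pi^*\eta)=0$ for all $Z\in\Z_r$, contradicting Proposition~\ref{P:periods}.

Consequently, there are finitely many elements of $\pi_*\Z_r^+$ whose convex hull $\mathcal K$ represents all classes in a neighborhood of $[T]$.
Fix a small $t>0$ and choose $Y\in\pi_*\Z_r^+$ so close to $T$ that some $Y'\in\mathcal K$ represents $[T]+\frac{1-t}t([T]-[Y])$.
Then $(1-t)Y+tY'$ represents $[T]$.
Since $\mathcal K$ is compact, this current lies in the interior of $\mathcal N$ if $t$ is small and $Y$ is close enough to $T$.

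Write it as $\pi_*\sum c_iP_i$ with $r$-cells $P_i$ and $c_i>0$.
Triangulating the union of the $P_i$, we see that $\partial\sum c_iP_i=0$ is a system of linear equations for the $c_i$ with integer coefficients.
On its solution space the homology class is a linear map defined over $\mathbb Q$.
We may therefore replace the $c_i$ by nearby positive rational numbers, keeping the boundary zero, and keeping the class if it is rational.
Let $m$ be a common denominator and put $Z:=\sum mc_iP_i$.

The last assertion holds since, for $z\in U_r$, the differential $d\pi_z$ differs by $O(r)$ from the orthogonal projection onto $T_{\pi(z)}M$.
\end{proof}

\begin{remark}[Exceptional holonomy]
Let $\phi$ be a torsion free $G_2$ structure on a closed connected manifold.
The invariant average of the associative planes is a positive multiple of the $3$-vector dual to $\phi$.
Hence $\eta\mapsto\int_M\eta\wedge*\phi$ is a closed $E$-positive current, where $E$ is the bundle of associative planes.
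By Example~\ref{Ex:G2} and Theorem~\ref{T:cycles} there are nonzero cycles all of whose tangent planes are arbitrarily close to associative.
The same applies to coassociative and to Cayley planes.
\end{remark}

\subsection{Smoothing two-dimensional cycles}

From now on $(M,J)$ is almost Hermitian of dimension $2n\geq4$, with fundamental form $\omega$, which need not be closed.
In this subsection $E$ is the bundle of complex lines.
Surfaces are oriented and may be disconnected.

The cone angles at the vertices of a polyhedral cycle can be arbitrarily large.
We will cap off each vertex by a holomorphic disc, with estimates that do not depend on the angle.

\begin{proposition}\label{P:smooth}
There is a constant $C$ such that the following holds for all small $r$.
If $Z\neq0$ is a finite sum of $r$-cells with $\partial Z=0$, then every neighborhood of $\pi_*Z$ contains a closed, smoothly immersed, $Cr$-holomorphic surface homologous to $\pi_*Z$.
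If $n\geq3$, this surface may be assumed to be embedded.
\end{proposition}

\begin{proof}
The letter $C$ will denote constants independent of $r$ and $Z$.
Triangulate the union of the cells, compatibly with each of them, and write $Z$ as a sum of triangles which are $r$-cells.
Since $\partial Z=0$, every edge occurs equally often with either orientation.
Gluing the triangles along pairs of oppositely oriented edges, we obtain a closed oriented surface $\Sigma$ with a flat cone metric, and a map $u\colon\Sigma\to U_r$ which is isometric on each triangle and represents $Z$.
We regard $\Sigma$ as a Riemann surface and put $v:=\pi\circ u$.

Away from the vertices, $v$ has the following property:
\begin{itemize}
\item[$(*)$]
Every point $y$ has a flat coordinate neighborhood on which $dv$ is, almost everywhere, within $Cr$ of a fixed complex linear isometric map $\C\to T_{v(y)}M\subseteq\R^N$.
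\end{itemize}
In the interior of a triangle this follows from the definition of an $r$-cell.
Along an edge, the tangential derivatives from both sides agree, and on either side the normal derivative is within $Cr$ of $J$ applied to the tangential one.

Consider a vertex $y$ of cone angle $\ell$, with polar coordinates $\rho\geq0$ and $\theta\in\R/\ell\mathbb Z$.
Choose a chart of $M$ with values in $\C^n$, centered at $v(y)$, whose differential at $v(y)$ is unitary.
In this chart $v(\rho,\theta)=\rho\gamma(\theta)+O(\rho^2)$, and the differential of the error term is $O(\rho)$.
The loop $\gamma$ is piecewise smooth and satisfies
\begin{equation}\label{E:link}
\bigl||\gamma|-1\bigr|\leq Cr,\qquad|\gamma'-i\gamma|\leq Cr.
\end{equation}
Integrating the derivative of $e^{-i\theta}\gamma(\theta)$, we get
\begin{equation}\label{E:drift}
\bigl|\gamma(\theta-\tau)-e^{-i\tau}\gamma(\theta)\bigr|\leq Cr|\tau|,\qquad\tau\in\R.
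\end{equation}

Fix $\chi\in C_c^\infty\bigl((\frac12,\frac32)\bigr)$ with $\chi(1)=1$.
Let $k_s$ be the Schwartz function determined by $\int k_s(\tau)e^{-i\sigma\tau}d\tau=\chi(\sigma)e^{\sigma s}$.
Write $\gamma=\sum_\sigma\gamma_\sigma e^{i\sigma\theta}$, where $\sigma\in\frac{2\pi}\ell\mathbb Z$, and define
\[
h(s,\theta):=\sum_\sigma\chi(\sigma)\gamma_\sigma e^{\sigma(s+i\theta)}=\int_\R k_s(\tau)\gamma(\theta-\tau)\,d\tau.
\]
This is a polynomial in $\zeta=e^{2\pi(s+i\theta)/\ell}$.
For $-3\leq s\leq0$ the integrals $\int(1+|\tau|)|k_s(\tau)|\,d\tau$ are bounded, and they do not involve $\ell$.
On this annulus, \eqref{E:drift} and \eqref{E:link} therefore give
\[
|h-e^s\gamma|\leq Cr\qquad\text{and}\qquad|\partial_\theta h-ie^s\gamma|\leq Cr.
\]
Since $\partial_sh=-i\partial_\theta h$, the map $h$ and its first derivatives are within $Cr$ of those of the cone $e^s\gamma(\theta)$ there.
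As $n\geq2$, the image of $dh/d\zeta$ has measure zero in $\C^n$.
After adding a small generic linear term to $h$, we may thus also assume that $h$ is an immersion.

Put $\rho=te^s$, where $t>0$ is small, and fix a smooth function $\psi\colon\R\to[0,1]$ with $\psi(s)=0$ for $s\leq-1$ and $\psi(s)=1$ for $s\geq0$.
On the disc $\{s\leq0\}$ replace $v$ by $(1-\psi)th+\psi v$.
As $t\to0$, the map $v(te^s,\theta)/t$ converges to $e^s\gamma(\theta)$ in the Lipschitz norm on $-3\leq s\leq0$.
For small $t$ the new map therefore still satisfies $(*)$ where $s>-3$, with a larger constant $C$.
On $\{s<-1\}$ it is a smooth immersion, holomorphic for the standard structure of the chart.
Its image shrinks to $v(y)$ as $t\to0$, so it is $r$-holomorphic for $J$ if $t$ is small.
The modification takes place in a small ball and involves area $O(t^2)$.
We perform it at every vertex and continue to call the resulting map $v$.

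Now mollify $v$, as a map into $\R^N$, in flat charts, and patch the results by a partition of unity, leaving $v$ unchanged on the discs $\{s\leq-2\}$.
Then compose with $\pi$.
The condition on $dv$ in $(*)$ is convex, and the terms involving derivatives of the partition of unity tend to zero with the mollification parameter.
We thus obtain smooth $Cr$-holomorphic immersions.
They converge to $v$ uniformly, with differentials converging boundedly almost everywhere.
Hence they are homotopic to $v$ and converge to it as currents.
If $n\geq3$, a generic $C^1$ small perturbation is an embedding.
\end{proof}

\subsection{Almost holomorphic cycles and surfaces}

By an \emph{$\ep$-holomorphic cycle} of dimension $2k$ we mean an $(E,\ep)$-cycle for the bundle $E$ of complex $k$-planes.

\begin{theorem}\label{T:main}
Let $(M,J)$ be a closed connected almost complex manifold of dimension $2n$, and let $T$ be a nonzero current of dimension $2k$, where $0<k<n$.
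Then the following hold true:
\begin{enumerate}[(a)]
\item\label{I:iff}
$T$ is closed and strongly positive if and only if there are integers $m_j\geq1$ and $\ep_j$-holomorphic cycles $Z_j$ such that $\ep_j\to0$ and $\frac1{m_j}Z_j\to T$.
\item\label{I:class}
In this case, if $[T]$ is rational, we may assume $[Z_j]=m_j[T]$ in $H_{2k}(M;\R)$.
\item\label{I:surf}
If $k=1$, we may moreover assume that each $Z_j$ is a smoothly immersed closed surface, which is embedded if $n\geq3$.
\end{enumerate}
\end{theorem}

\begin{proof}
The form $\omega^k/k!$ takes the value $1$ on complex $k$-planes.
For small $\ep$, the total volume of the simplices of an $\ep$-holomorphic cycle $Z$ is thus at most $2Z(\omega^k/k!)$.

Suppose $\frac1{m_j}Z_j\to T$ with $\ep_j\to0$.
Then $T$ is closed.
The distributions of the tangent planes of $\frac1{m_j}Z_j$ are positive measures of bounded mass on the Grassmann bundle.
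A subsequence converges to a measure supported on the complex planes, and this measure represents $T$ as in \eqref{E:positive}.

Conversely, suppose $T$ is closed and strongly positive.
Choose a sequence $\eta_1=\omega^k,\eta_2,\dotsc$ which is $C^0$ dense in $\Omega^{2k}(M)$.
By Example~\ref{Ex:complex} and Theorem~\ref{T:cycles} there are $\frac1j$-holomorphic cycles $Z_j$ and integers $m_j$ such that
\[
\bigl|\tfrac1{m_j}Z_j(\eta_i)-T(\eta_i)\bigr|<\tfrac1j,\qquad1\leq i\leq j,
\]
and such that (\ref{I:class}) holds.
If $k=1$, Proposition~\ref{P:smooth} allows us to choose them as in (\ref{I:surf}).
The inequality for $i=1$ bounds the masses of $\frac1{m_j}Z_j$, and so these currents converge to $T$.
\end{proof}

If $J$ is tamed by a symplectic form, then $\ep$-holomorphic surfaces are symplectic for small $\ep$.
In dimension at least six, every closed positive two-dimensional current is therefore a limit of rescaled symplectic submanifolds.
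The following two consequences do not presuppose a symplectic form.

\begin{corollary}\label{C:closing}
Every closed almost complex manifold $(M,J)$ of dimension $2n\geq4$ contains a nonempty closed immersed $\ep$-holomorphic surface, for every $\ep>0$.
If $n\geq3$, then the smooth almost complex structures which admit an embedded closed holomorphic curve are $C^0$ dense in the space of all almost complex structures on $M$.
\end{corollary}

\begin{proof}
We may assume $M$ connected.
A two-form which is positive on complex lines is nondegenerate, and on a closed manifold it cannot be exact.
By Proposition~\ref{P:sullivan}(\ref{I:Sa}), applied to the zero class, there is a nonzero closed positive current of dimension two.
Theorem~\ref{T:main} now provides an $\ep$-holomorphic surface $\Sigma$, embedded if $n\geq3$.

In the latter case, and for small $\ep$, the complex line nearest to $T_x\Sigma$ depends smoothly on $x\in\Sigma$.
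Choose an automorphism $\Phi$ of $TM|_\Sigma$, within $O(\ep)$ of the identity, which maps these lines to the tangent planes of $\Sigma$.
Using a cutoff function, extend it to an automorphism of $TM$ within $O(\ep)$ of the identity.
Then $\Sigma$ is holomorphic for $\Phi J\Phi^{-1}$.
\end{proof}

\begin{corollary}\label{C:tame}
For a closed connected almost complex manifold $(M,J)$ of dimension at least four the following hold true:
\begin{enumerate}[(a)]
\item\label{I:tame}
$J$ is tamed by a symplectic form if and only if, for some $\ep>0$, no nonempty closed immersed $\ep$-holomorphic surface is null-homologous over $\R$.
\item\label{I:kleiman}
A class $a\in H^2(M;\R)$ contains a symplectic form taming $J$ if and only if there is $\ep>0$ such that $\langle a,[\Sigma]\rangle\geq\ep\area(\Sigma)$ for all closed immersed $\ep$-holomorphic surfaces $\Sigma$.
\end{enumerate}
In dimension at least six it suffices to consider embedded surfaces.
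\end{corollary}

\begin{proof}
A taming form is bounded below by a positive constant on all planes sufficiently close to complex lines.
So both conditions are necessary.

If $J$ is not tamed, then Proposition~\ref{P:sullivan}(\ref{I:Sb}) gives a nonzero closed positive current $T$ with $[T]=0$.
This class is rational, and Theorem~\ref{T:main} yields null-homologous $\ep$-holomorphic surfaces for every $\ep$.
This shows (\ref{I:tame}).

Suppose the inequality in (\ref{I:kleiman}) holds and let $T$ be a nonzero closed positive current of dimension two.
Write $T=\lim\frac1{m_j}\Sigma_j$ as in Theorem~\ref{T:main}(\ref{I:surf}).
Since $\area(\Sigma_j)\geq\int_{\Sigma_j}\omega$, we get $\langle a,[T]\rangle\geq\ep T(\omega)>0$.
Now apply Proposition~\ref{P:sullivan}(\ref{I:Sa}).
\end{proof}

\begin{remark}[The error cannot be removed]
In Theorem~\ref{T:main} one cannot take $\ep_j=0$.
For $k=1$ this is shown by a complex torus without curves, and for $k=2$ by the example in \cite{BH17}, where the manifold is projective and the class is rational.
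\end{remark}

\appendix
\section{Sullivan's duality}

We recall, with its short proof, the form of Sullivan's theorem \cite{S76} used above.
Let $(M,J)$ be a closed almost Hermitian manifold and let $E$ be its bundle of complex lines.
A nonzero measure $\lambda$ in \eqref{E:positive} defines a nonzero current, since $T(\omega)=\lambda(E)$.

\begin{proposition}\label{P:sullivan}
The following hold true:
\begin{enumerate}[(a)]
\item\label{I:Sa}
If no form in the class $a\in H^2(M;\R)$ is positive on $E$, then there is a nonzero closed $E$-positive current $T$ with $\langle a,[T]\rangle\leq0$.
\item\label{I:Sb}
If no closed two-form is positive on $E$, then there is a nonzero closed $E$-positive current $T$ with $[T]=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every two-form defines a continuous function on $E$.
In (\ref{I:Sa}), the forms representing $a$ give an affine subspace of $C(E)$ which is disjoint from the open convex cone of positive functions.
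Separating the two, we obtain a nonzero positive measure $\lambda$ which is nonpositive on this affine subspace.
The associated current $T$ then annihilates exact forms and satisfies $\langle a,[T]\rangle\leq0$.
For (\ref{I:Sb}) we use the linear subspace of all closed forms instead, and obtain a current which annihilates them.
\end{proof}

\end{document}
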